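\documentclass[12pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Salem Numbers, Tori, and the Spectra of K\"ahler Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine the possible magnitudes of the cohomological eigenvalues of an automorphism of a complex projective manifold: in every dimension, they are given in terms of the dynamical degrees by the formula that holds on complex tori. We prove a slightly weaker statement for all compact K\"ahler manifolds. Our results contain both the Salem property of surface entropies and Serre's K\"ahler analogue of the Riemann hypothesis.
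\end{abstract}

\section{Overview}

The cohomological action of an automorphism of a \(d\)-dimensional complex torus can be read from a single matrix: if \(\gamma_1,\dots,\gamma_d\) are the eigenvalues on \(H^{1,0}\), then the eigenvalues on \(H^k\) are the products of \(k\) of the \(2d\) numbers \(\gamma_i\) and \(\overline{\gamma_i}\). Reschke \cite{Res} starts from this description to classify two-dimensional tori by their entropies. On an arbitrary compact K\"ahler surface there is no such matrix, but the Hodge index theorem forces the eigenvalues on \(H^2\) to have the same magnitudes \(\lambda\), \(1\), and \(\lambda^{-1}\) as on a torus (\cite{Can},\cite{McM}). This is why positive entropies of surface automorphisms are logarithms of Salem numbers (among which we count reciprocal quadratic integers), and it is the basis of the work on which numbers occur. Here, we find the corresponding statement in every dimension and every cohomological degree.

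Let \(f\) be an automorphism of a compact K\"ahler manifold \(X\) of dimension \(d\). The dynamical degree \(\lambda_p\) is the spectral radius of \(f^*\) on \(H^{p,p}(X)\), and the topological entropy of \(f\) is \(\max_p \log(\lambda_p)\) by work of Gromov \cite{Gro} and Yomdin \cite{Yom}. The \emph{multipliers} of \(f\) are the ratios \(\mu_p=\lambda_p/\lambda_{p-1}\). They satisfy
\[\mu_1 \geq \dots \geq \mu_d \quad \text{and} \quad \mu_1 \cdots \mu_d=1.\]
On a torus, the multipliers are the numbers \(|\gamma_i|^2\).

\begin{theorem}
Let \(f\) be an automorphism of a compact K\"ahler manifold \(X\) of dimension \(d\), and let \(\alpha\) be an eigenvalue of \(f^*\) on \(H^k(X,\mathbb{C})\).
\begin{itemize}
\item[1)] There are integers \(n_i \geq 0\) with \(n_1+\dots+n_d \leq k\) such that
\[|\alpha|^2=\mu_1^{n_1} \cdots \mu_d^{n_d}.\]
\item[2)] If \(X\) is projective, then the \(n_i\) can be chosen in \(\{0,1,2\}\).
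\end{itemize}
\end{theorem}
\noindent (See \S 4.3 below for the proof.)

On a torus, every choice of \(n_i \in \{0,1,2\}\) with sum \(k\) occurs, and smaller sums occur on blow-ups. (See \S 5.1 below.) Thus the whole spectrum of a projective automorphism lies on the at most \(3^d\) circles that carry the spectrum of a torus automorphism, however large the Betti numbers are. The Galois conjugates of the dynamical degrees lie on the same circles. In particular, in the K\"ahler case every conjugate of \(\lambda_1\) has magnitude \(1\), \(\sqrt{\mu_i}\), or \(\sqrt{\mu_i\mu_j}\). (See \S 6.1 below.) We do not know whether (2) holds for non-projective manifolds when \(k \geq 3\).

Theorem 1.1 rests on a result that applies to non-invertible maps as well. Let \(f\) be a surjective holomorphic self-map of \(X\) of degree \(\delta\). Call a finite set \(\Sigma \subseteq (0,\infty)\) \emph{admissible} if some K\"ahler class is a sum of generalized eigenvectors of \(f^*\) with eigenvalues in \(\Sigma\); such sets always exist. Given \(\zeta \in \mathbb{C}\) with \(|\zeta|=1\) and integers \(j_t \geq 0\) for \(t \in \Sigma\), the corresponding \emph{block} is the family of pairs
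\[(\alpha,k)=\Big(\zeta\sqrt{\delta}\prod_{t \in \Sigma} t^{y_t/2},\ d+\sum_{t \in \Sigma} y_t\Big), \qquad y_t \in \{-j_t,-j_t+2,\dots,j_t\}.\]

\begin{theorem}
Let \(f\) be a surjective holomorphic self-map of a compact K\"ahler manifold \(X\), and let \(\Sigma\) be admissible.
\begin{itemize}
\item[1)] If \(\alpha\) is an eigenvalue of \(f^*\) on \(H^k(X,\mathbb{C})\), then \(|\alpha|^2\) is a product of \(k\) elements of \(\Sigma\), with repetition allowed.
\item[2)] The pairs \((\alpha,k)\), where \(\alpha\) runs with multiplicity through the eigenvalues of \(f^*\) on \(H^k(X,\mathbb{C})\), can be partitioned into blocks.
\end{itemize}
\end{theorem}
\noindent (See \S 3.3 below for the proof.)

Serre's theorem \cite{Ser}, that \(|\alpha|=q^{k/2}\) when \(f^*\) multiplies a K\"ahler class by \(q\), is the case \(\Sigma=\{q\}\). The proof of Theorem 1.1 also shows that invariant subvarieties behave like invariant subtori. Below, the multipliers of the restriction of \(f\) to a singular subvariety are computed on an equivariant resolution.

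\begin{theorem}
Let \(f\) be an automorphism of a projective manifold, and let \(Y\) be an irreducible subvariety with \(f(Y)=Y\). Then each \(t \neq 1\) occurs at most as many times among the multipliers of \(f|_Y\) as among those of \(f\).
\end{theorem}
\noindent (See \S 6.2 below for the proof.)

The closest earlier results are as follows. Oguiso \cite{Ogu} extended the Salem property to hyperk\"ahler manifolds. Lo Bianco \cite{LoB} described the conjugates of the dynamical degrees on threefolds, and located the remaining eigenvalues on \(H^2\) up to an undetermined exponent. (See \S 5.2 below.) In arbitrary dimension, Dinh \cite{Din} bounded the eigenvalues on \(H^{p,q}\) by \(\sqrt{\lambda_p\lambda_q}\), and Xie \cite{Xi1} compared numerical and cohomological spectra in all characteristics. Xie \cite{Xi2} also introduced the spectrum of an invariant cone and computed it for the big and ample cones of a projective variety in terms of multipliers. Lemma 2.1(1) and the second half of Proposition 2.2 follow his ideas.

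Serre's argument compares the Hodge metrics of a K\"ahler class and of its pull-back, which in his setting are proportional. We use a K\"ahler class whose components in the generalized eigenspaces of \(f^*\) can be rescaled independently over a very long range. A monotonicity formula shows that, somewhere in this range, the components nearly generate commuting copies of \(\mathfrak{sl}_2\), and the magnitudes of the eigenvalues are then the weights of this action. The model for this step is the \(\mathrm{SL}_2\)-orbit theorem of Schmid \cite{Sch} and Cattani, Kaplan, and Schmid \cite{CKS}, and the monotone quantity imitates the one used by Kronheimer \cite{Kro} for Nahm's equations. We do not use their results.

\section{K\"ahler Classes Adapted to a Map}

\subsection{Invariant Cones}

Let \(\phi\) be an invertible linear map of a finite-dimensional real vector space \(E\), and let \(\mathcal{K} \subseteq E\) be a non-empty open convex cone with \(\phi(\mathcal{K}) \subseteq \mathcal{K}\). For \(t>0\), let \(V_t\) be the generalized eigenspace of \(\phi\) for \(t\). Given a finite set \(\Sigma \subseteq (0,\infty)\), we write \(V=\bigoplus_{t \in \Sigma}V_t\), and we call \(\Sigma\) admissible if \(V\) meets \(\mathcal{K}\). For \(\omega=\sum \omega_t \in V\) and \(x \in \mathbb{R}^\Sigma\), set
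\[\omega(x)=\sum_{t \in \Sigma} e^{x_t}\omega_t.\]
We say that \(\omega\) is \emph{\(R\)-stable} if \(\omega(x) \in \mathcal{K}\) whenever \(\|x\|_\infty \leq R\).

A \emph{positive eigenfunctional} is a non-zero \(\xi \in E^*\) that is non-negative on \(\mathcal{K}\) and satisfies \(\xi \circ \phi=t\xi\); necessarily \(t>0\). By Brouwer's fixed-point theorem, any non-zero \(\phi\)-invariant closed convex cone of functionals that are non-negative on \(\mathcal{K}\) contains a positive eigenfunctional.

\begin{lemma}
\mbox{}
\begin{itemize}
\item[1)] If \(\Sigma\) contains the eigenvalue of every positive eigenfunctional, then \(\Sigma\) is admissible.
\item[2)] If \(\Sigma\) is admissible, then \(V\) contains an \(R\)-stable vector for every \(R\).
\end{itemize}
\end{lemma}

\emph{Proof:} If \(V\) misses \(\mathcal{K}\), then some non-zero functional is non-negative on \(\mathcal{K}\) and vanishes on \(V\). So some positive eigenfunctional vanishes on \(V\). An eigenfunctional with eigenvalue \(t\) is determined by its restriction to \(V_t\); thus its eigenvalue is not in \(\Sigma\). This proves (1).

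For (2), we may take \(E=V\). Let \(u\) be an operator that acts on each \(V_t\) by a positive scalar. We claim that \(\mathcal{K}\) meets \(u^{-1}(\mathcal{K})\). Otherwise, some non-zero functional is non-negative on \(\mathcal{K}\) and non-positive on \(u^{-1}(\mathcal{K})\). Since \(u\) commutes with \(\phi\), some positive eigenfunctional \(\xi\) has this property. But \(\xi \circ u^{-1}\) is a positive multiple of \(\xi\), so \(\xi\) vanishes on \(\mathcal{K}\), which is impossible.

Now \(\mathcal{K} \cap u^{-1}(\mathcal{K})\) is again a non-empty open convex invariant cone, so the claim can be applied repeatedly. Applying it to the finitely many operators \(\omega \mapsto \omega(x)\) with \(x \in \{-R,R\}^\Sigma\) gives a vector that is \(R\)-stable by convexity. \(\Box\)

\medskip
A surjective holomorphic self-map \(f\) of a compact K\"ahler manifold acts bijectively on cohomology and is finite, so \(f^*\) maps the K\"ahler cone into itself by the criterion of Demailly and P\u{a}un \cite{D_P}. Thus Lemma 2.1 applies to \(\phi=f^*\) on \(H^{1,1}(X,\mathbb{R})\).

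\subsection{The K\"ahler Cone of an Automorphism}

We use two results on positivity. The first is due to Popovici \cite{Pop}: if \(A\) and \(B\) are K\"ahler classes with \(A^d>dA^{d-1}B\), then \(A-B\) is big. The second is a case of Demailly's regularization theorem (\cite{Dem}, Theorem 1.1). Let \(\kappa\) be a K\"ahler form whose pull-back, added to the curvature of some smooth metric on \(\mathcal{O}_{T_X}(1)\), is semi-positive. If a class \(\beta\) contains a closed positive current whose Lelong numbers are all less than \(c\), then \(\beta+c[\kappa]\) is nef.

\begin{proposition}
If \(f\) is an automorphism of a compact K\"ahler manifold, then \(\{1,\mu_1,\dots,\mu_d\}\) is admissible for the K\"ahler cone.
\end{proposition}

\emph{Proof:} Let \(\xi\) be a positive eigenfunctional with eigenvalue \(t \neq 1\). By Lemma 2.1, it suffices to show that \(t\) is a multiplier.

Choose \(\kappa\) as in Demailly's theorem. Since \(f\) preserves \(T_X\), each form \((f^n)^*\kappa\) with \(n \in \mathbb{Z}\) satisfies the same hypothesis; let \(\kappa_n\) be its class. If \(\beta\) is pseudo-effective, then there is a \(c\) such that \(\beta+c\kappa_n\) is nef for every \(n\). So \(\xi(\beta) \geq -ct^n\xi(\kappa_0)\) for every \(n \in \mathbb{Z}\), and hence \(\xi(\beta) \geq 0\).

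Set \(A_n=t^{-n}\kappa_n+t^n\kappa_{-n}\), so that \(\xi(A_n)=2\xi(\kappa_0)>0\). Then \(A_n-3\kappa_0\) is not big, and Popovici's theorem gives
\[A_n^d \leq 3d\,A_n^{d-1}\kappa_0.\]
The spectral radius of \((f^{-1})^*\) on \(H^{q,q}(X)\) is \(\lambda_{d-q}\). Thus, as \(n \rightarrow \infty\),
\[\kappa_n^p\kappa_{-n}^{d-p}=\kappa_{2n}^p\kappa_0^{d-p}=\lambda_p^{2n+o(n)} \quad \text{and} \quad \kappa_n^p\kappa_{-n}^{d-1-p}\kappa_0 \leq (\lambda_p\lambda_{p+1})^{n+o(n)}.\]
Set \(u_p=t^{d-2p}\lambda_p^2\). Comparing growth rates gives
\[\max_p u_p \leq \max_p \sqrt{u_pu_{p+1}}.\]
So \(u_p=u_{p+1}\) for some \(p\), which means that \(t=\mu_{p+1}\). \(\Box\)

\section{Hodge Metrics on Cohomology}

Write \(H=H^*(X,\mathbb{C})\), and let \(h\) be the operator that acts on \(H^k\) by \(k-d\). We regard cohomology classes as operators on \(H\) via the cup product. A K\"ahler form gives \(H\) the \(L^2\) inner product of harmonic representatives. By Weil's formula for the Hodge star, this inner product \(\langle\,,\rangle_\omega\) depends only on the K\"ahler class \(\omega\). It is a smooth function of \(\omega\), determined by the cup product, the Hodge decomposition, complex conjugation, and integration over \(X\).

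Adjoints and Hilbert--Schmidt norms of operators are taken with respect to \(\langle\,,\rangle_\omega\). The adjoint \(\Lambda=\omega^*\) satisfies \([\omega,\Lambda]=h\). In this section, \(C\) denotes constants that depend only on \(X\) and \(\Sigma\).

\subsection{A Monotonicity Formula}

\begin{lemma}
Let \(\omega\) be a K\"ahler class, let \(a\) be a real \((1,1)\)-class, and set \(h_a=[a,\Lambda]\).
\begin{itemize}
\item[1)] If \(2\omega+a\) and \(2\omega-a\) are K\"ahler, then \(\|a\| \leq C\).
\item[2)] The derivative of \(\langle u,v\rangle_{\omega+\tau a}\) at \(\tau=0\) is \(-\langle h_au,v\rangle_\omega\). In particular, \(h_a\) is self-adjoint.
\end{itemize}
\end{lemma}

\emph{Proof:} For (1), choose K\"ahler forms \(\Omega_\pm\) in \(2\omega \pm a\). Then \(\Omega=(\Omega_++\Omega_-)/4\) is a K\"ahler form in \(\omega\), and \(a\) contains the form \((\Omega_+-\Omega_-)/2\), which lies between \(-2\Omega\) and \(2\Omega\). Wedging with this form is bounded pointwise, and harmonic projection does not increase \(L^2\) norms.

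For (2), choose a K\"ahler form \(\Omega\) in \(\omega\), a real closed \((1,1)\)-form \(\Theta\) in \(a\), and an \(\Omega\)-harmonic form \(u\). At a point, take an \(\Omega\)-orthonormal frame in which \(\Theta\) is diagonal with entries \(\theta_i\). The operator \([\Theta,\Lambda]\) multiplies \(dz_I \wedge d\overline{z}_J\) by
\[\sum_{i \in I}\theta_i+\sum_{i \in J}\theta_i-\sum_{i=1}^d\theta_i.\]
This is minus the logarithmic derivative at \(\tau=0\) of the squared norm of \(dz_I \wedge d\overline{z}_J\) times the volume form, for the metric \(\Omega+\tau\Theta\). So the squared \(L^2\) norm of \(u\) has derivative \(-\langle [\Theta,\Lambda]u,u\rangle_{L^2}\). Since \(u\), \(\Lambda u\), and \(\Omega \wedge u\) are harmonic, this equals \(-\langle h_au,u\rangle_\omega\). Finally, the squared \(L^2\) norm of \(u\) is at least \(\langle u,u\rangle_{\omega+\tau a}\), with equality at \(\tau=0\); so the two functions have the same derivative there. \(\Box\)

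\medskip
The failure of \((a,h_a,a^*)\) to satisfy the relations of \(\mathfrak{sl}_2\) is measured by
\[P_a=h_a-[a,a^*] \quad \text{and} \quad Q_a=2a-[h_a,a].\]

\begin{proposition}
Let \(b\) and \(\theta\) be real \((1,1)\)-classes, and set \(a=e^\tau\theta\) and \(\omega=a+b\). On any interval of values of \(\tau\) for which \(\omega\) is K\"ahler, the function
\[\Phi_a=\tfrac{1}{2}\Tr(h_a^2)+\Tr(Q_aa^*)\]
satisfies \(\Phi_a'=\|P_a\|^2+\|Q_a\|^2\).
\end{proposition}

\emph{Proof:} We have \(\omega'=a'=a\). By Lemma 3.1(2), any family of operators \(F\) satisfies
\[(F^*)'=(F')^*+[h_a,F^*].\]
Since \(a\) commutes with \(\omega\), the Jacobi identity gives \([h_a,\omega]=[h,a]=2a\). Taking adjoints gives \([h_a,\Lambda]=-2a^*\). So \(\Lambda'=a^*+[h_a,\Lambda]=-a^*\), and therefore
\[h_a'=P_a, \qquad Q_a'=Q_a-[P_a,a], \qquad (a^*)'=a^*+[h_a,a^*]=Q_a^*-a^*.\]
Using \(\Tr([P_a,a]a^*)=\Tr(P_a[a,a^*])\), we obtain
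\[\Phi_a'=\Tr(h_aP_a)-\Tr(P_a[a,a^*])+\Tr(Q_aQ_a^*)=\Tr(P_a^2)+\|Q_a\|^2.\]
This is the claim, since \(P_a\) is self-adjoint. \(\Box\)

\subsection{Split Limits}

Let \(f\) be a surjective holomorphic self-map of \(X\) of degree \(\delta\), and let \(\Sigma\) be admissible for the K\"ahler cone. For a K\"ahler class \(\omega \in V\), set
\[\epsilon(\omega)=\sum_{t \in \Sigma}\big(\|P_{\omega_t}\|^2+\|Q_{\omega_t}\|^2\big).\]

\begin{lemma}
If \(R \geq 1\) and \(\theta \in V\) is \(2R\)-stable, then there is an \(x\) with \(\|x\|_\infty \leq R\) such that \(\epsilon(\theta(x)) \leq C/R\).
\end{lemma}

\emph{Proof:} For \(x\) in the cube \([-R,R]^\Sigma\), the class \(\omega=\theta(x)\) is \(1\)-stable, so \(2\omega \pm \omega_t\) is K\"ahler. By Lemma 3.1(1), the operators \(\omega_t\) and \(\Lambda=\sum\omega_t^*\) are bounded by \(C\), and hence \(|\Phi_{\omega_t}| \leq C\). By Proposition 3.2,
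\[\epsilon(\omega)=\sum_{t \in \Sigma}\frac{\partial\Phi_{\omega_t}}{\partial x_t}.\]
So the average of \(\epsilon\) over the cube is at most \(C/R\). \(\Box\)

\begin{definition}
A \emph{split sequence} is a sequence of classes \(\omega^{(R)} \in V\), with \(R \rightarrow \infty\), such that \(\omega^{(R)}\) is \(R\)-stable and \(\epsilon(\omega^{(R)}) \rightarrow 0\).
\end{definition}

Split sequences exist by Lemmas 2.1 and 3.3. Define operators \(\nu\) and \(\eta\) on \(H\) by letting them act on the generalized \(\alpha\)-eigenspace of \(f^*\) as \(\log|\alpha|\) and \(\alpha/|\alpha|\), respectively. Then \(\eta e^\nu\) and \(f^*\) have the same characteristic polynomial on each \(H^k\).

Given a split sequence, identify each of the graded Hermitian spaces \((H,\langle\,,\rangle_{\omega^{(R)}})\) with one fixed graded Hermitian space. Then \(\omega_t^{(R)}\), \(\nu\), and \(\eta\) become sequences of operators on that space.

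\begin{proposition}
Along a subsequence, these operators converge to limits \(a_t\), \(\nu_\infty\), and \(\eta_\infty\). Set \(h_t=[a_t,a_t^*]\). Then:
\begin{itemize}
\item[1)] The triples \((a_t,h_t,a_t^*)\) define mutually commuting representations of \(\mathfrak{sl}_2\), and \(\sum h_t=h\);
\item[2)] \(\eta_\infty\) is unitary and commutes with these representations; and
\item[3)] \(2\nu_\infty=\log(\delta)+\sum\log(t)h_t\).
\end{itemize}
\end{proposition}

\emph{Proof:} Write \(\omega=\omega^{(R)}\). The maps \(\eta\) and \(e^{\tau\nu}\), for \(\tau \in \mathbb{R}\), are ring automorphisms of \(H\) that preserve the Hodge decomposition and commute with complex conjugation. The first fixes \(\omega\) and the integral, so it is unitary. The second multiplies \(\omega_t\) by \(t^\tau\) and the integral by \(\delta^\tau\); so, for small \(\tau\),
\[\langle e^{\tau\nu}u,e^{\tau\nu}v\rangle_{e^{\tau\nu}\omega}=\delta^\tau\langle u,v\rangle_\omega.\]
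Differentiating by means of Lemma 3.1(2) gives
\begin{equation}
\nu+\nu^*=\log(\delta)+\sum_{t \in \Sigma}\log(t)h_{\omega_t}.
\end{equation}
The operators \(\omega_t\) are bounded by Lemma 3.1(1). Since \(\Tr(\nu^2)\) is a fixed real number and
\[2\|\nu\|^2=\|\nu+\nu^*\|^2-2\Tr(\nu^2),\]
\(\nu\) is bounded as well. So a subsequence converges.

Because \(\epsilon(\omega) \rightarrow 0\), we have \(h_{\omega_t} \rightarrow h_t\) and \([h_t,a_t]=2a_t\). Thus each triple defines a representation of \(\mathfrak{sl}_2\), possibly the trivial one, and \(\sum h_t=h\). Let \(s \neq t\). Since \(a_s\) commutes with \(a_t\), it is a sum of highest weight vectors for the adjoint action of the triple indexed by \(t\). As \(\ad(h_t)\) is self-adjoint, it follows that \(\langle [h_t,a_s],a_s\rangle \geq 0\), with equality only if \(a_s\) commutes with that triple. On the other hand,
\[\sum_{t \neq s}[h_t,a_s]=[h-h_s,a_s]=0.\]
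So equality holds for each \(t \neq s\). Taking adjoints completes the proof of (1). The unitary operator \(\eta_\infty\) commutes with each \(a_t\), and hence with each \(a_t^*\); this is (2).

Let \(S=(\log(\delta)+\sum\log(t)h_t)/2\). By equation (1), \(A=\nu_\infty-S\) is skew-adjoint. Since \(\nu\) is a derivation, we have
\[[\nu_\infty,a_t]=\log(t)a_t=[S,a_t].\]
So \(A\) commutes with each \(a_t\), hence with each \(a_t^*\), and hence with \(S\). Therefore \(\nu_\infty\) is normal. Its eigenvalues are those of \(\nu\), which are real; so \(A=0\). \(\Box\)

\medskip
We call the data in Proposition 3.5 a \emph{split limit}. It determines two families of integers. First, let \(r_t\) be the largest eigenvalue of \(h_t\), so that \(a_t^{r_t} \neq 0\) and \(a_t^{r_t+1}=0\). Second, the line \(H^0\) is killed by every \(a_t^*\), so \(h_t\) acts on it by an integer \(-d_t\) with \(0 \leq d_t \leq r_t\). Since \(h=-d\) and \(\nu_\infty=0\) on \(H^0\),
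\begin{equation}
\sum_{t \in \Sigma}d_t=d \quad \text{and} \quad \prod_{t \in \Sigma}t^{d_t}=\delta.
\end{equation}
A monomial \(\prod a_t^{i_t}\) is non-zero on \(H^0\) exactly when \(i_t \leq d_t\) for all \(t\). Thus, when \(\sum i_t=d\), the intersection numbers of \(\omega=\omega^{(R)}\) satisfy
\begin{equation}
\lim_{R \rightarrow \infty}\frac{\prod\omega_t^{i_t}}{\omega^d}=
\begin{cases}
(\prod d_t!)/d! & \text{if \(i_t=d_t\) for all \(t\),} \\
0 & \text{otherwise.}
\end{cases}
\end{equation}

\subsection{Proof of Theorem 1.2}

\begin{proposition}
Fix a split limit, and let \(\alpha\) be an eigenvalue of \(f^*\) on \(H^k\). Then there are integers \(n_t\) such that
\[|\alpha|^2=\prod_{t \in \Sigma}t^{n_t}, \qquad \sum_{t \in \Sigma}n_t=k, \qquad 0 \leq n_t \leq 2r_t.\]
\end{proposition}

\emph{Proof:} Let \(u \in H^k\) be an eigenvector for \(\alpha\). As an operator, \(u\) is non-zero, commutes with every \(\omega_t^{(R)}\), and satisfies \([h,u]=ku\) and \([\nu,u]=\log|\alpha|\,u\). Rescale this operator to have norm one for \(\omega^{(R)}\), and pass to a further subsequence. The limit \(u_\infty \neq 0\) commutes with every \(a_t\) and satisfies
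\[[h,u_\infty]=ku_\infty \quad \text{and} \quad [\nu_\infty,u_\infty]=\log|\alpha|\,u_\infty.\]
Decompose \(u_\infty\) into joint eigenvectors of the operators \(\ad(h_t)\). Each component has these same properties. Take a non-zero component, and let \(n_t\) be its eigenvalue for \(\ad(h_t)\). The component is a highest weight vector for each triple, so \(n_t\) is a non-negative integer. Also \(n_t \leq 2r_t\), because the eigenvalues of \(h_t\) lie in \([-r_t,r_t]\). Parts (1) and (3) of Proposition 3.5 give \(\sum n_t=k\) and \(2\log|\alpha|=\sum n_t\log(t)\). \(\Box\)

\medskip
\noindent \emph{Proof of Theorem 1.2:} Part (1) is contained in Proposition 3.6. For (2), take a split limit and decompose each eigenspace of \(\eta_\infty\) into irreducible representations of \(\prod_t\mathfrak{sl}_2\). Consider a summand on which \(\eta_\infty=\zeta\), with highest weights \(j_t\). By Proposition 3.5, a vector of weights \(y_t\) in this summand has degree \(d+\sum y_t\), and \(\eta_\infty e^{\nu_\infty}\) multiplies it by \(\zeta\sqrt{\delta}\prod t^{y_t/2}\). So each summand contributes one block. In each degree, \(\eta_\infty e^{\nu_\infty}\) has the same characteristic polynomial as \(f^*\). \(\Box\)

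\section{Multiplicities on Projective Manifolds}

In this section, \(f\) is an automorphism of a projective manifold \(X\). We apply \S 2.1 to the ample cone in \(E=N^1(X)_\mathbb{R}\), taking \(\Sigma\) to be the set of all positive eigenvalues of \(\phi=f^*\) on \(E\). This set is admissible by Lemma 2.1, and \S 3 applies to the resulting ample classes. Our aim is to find a split limit in which \(r_t=d_t\) for every \(t \neq 1\). We do so by placing a third integer between the two.

\subsection{Pure Cycle Classes}

A subvariety \(Y\) of dimension \(j\) defines a symmetric \(j\)-linear form \((y_1,\dots,y_j) \mapsto y_1 \cdots y_j \cdot Y\) on \(E\). Let \(\mathcal{P}_j\) be the closed convex cone generated by these forms; it is invariant under \(f\) and \(f^{-1}\). A non-zero \(T \in \mathcal{P}_j\) is positive on ample classes. Inserting an ample class into \(T\) gives a non-zero element of \(\mathcal{P}_{j-1}\).

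\begin{definition}
A form \(T \in \mathcal{P}_j\) is \emph{\(t\)-pure} if it vanishes on \(V_{s_1} \times \dots \times V_{s_j}\) for all \((s_1,\dots,s_j) \neq (t,\dots,t)\) in \(\Sigma^j\). Let \(\rho_t\) be the largest \(j\) such that \(\mathcal{P}_j\) contains a non-zero \(t\)-pure form.
\end{definition}

Inserting ample classes from \(V\) shows that there are non-zero \(t\)-pure forms in every dimension \(j \leq \rho_t\). The next lemma uses the technique of differentiating sections, as in \cite{EKL}. Its point is that \(b\) does not depend on \(M\).

\begin{lemma}
Let \(1 \leq j \leq d\), and let \(A\) and \(L\) be ample rational classes such that
\[L^{d-j+1}A^{j-1}>2d\,L^{d-j}A^j.\]
Then there is a \(b \geq 0\) such that
\[T(L-2A+bM,A,\dots,A) \geq 0\]
for every \(T \in \mathcal{P}_j\) and every ample line bundle \(M\) for which \(T_X \otimes M\) is globally generated.
\end{lemma}

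\emph{Proof:} After scaling both classes, we may assume that they are line bundles and that \(A\) is very ample. Set \(\beta=L-2A\) and \(B=|A|^{j-1}\), and let
\[I=\{(x,D_1,\dots,D_{j-1}) \in X \times B \mid x \in D_1 \cap \dots \cap D_{j-1}\}.\]
The projection \(\pi:I \rightarrow X\) is smooth with irreducible fibers. By Siu's inequality (\cite{Laz}, Theorem 2.2.15), \(\beta\) is big on every smooth complete intersection \(S=D_1 \cap \dots \cap D_{j-1}\). By semicontinuity and Baire's theorem, one multiple \(m\beta\) with \(m \geq 1\) has a section on all of them. So, for some line bundle \(G\) on \(B\), there is a non-zero section \(\sigma\) on \(I\) of the line bundle \(\mathcal{L}=m\pi^*\beta+G\). Let \(n_0\) bound the multiplicities of \(\sigma\) at all points of \(I\).

Let \(Y\) be a subvariety of dimension \(j\), and let \(n \leq n_0\) be the generic order of vanishing of \(\sigma\) along the integral variety \(I_Y=\pi^{-1}(Y)\). The \(n\)-jet of \(\sigma\) restricts to a non-zero section of \(\mathrm{Sym}^n\Omega_I \otimes \mathcal{L}\) on \(I_Y\). At a general point of \(I_Y\), this section lies in the symmetric power of the conormal space of \(I_Y\), and that space is contained in \(\pi^*\Omega_X\). So it is a section of \(\mathrm{Sym}^n\pi^*\Omega_X \otimes \mathcal{L}\). Since \(\Omega_X\) is a subbundle of a direct sum of copies of \(M\), we obtain a non-zero section of \(\mathcal{L}+n\pi^*M\) on \(I_Y\).

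A general fiber of \(I_Y \rightarrow B\) is a curve \(Y \cap S\), and this section has only finitely many zeros on it. Thus \((m\beta+nM)A^{j-1} \cdot Y \geq 0\), and we can take \(b=n_0/m\). \(\Box\)

\begin{proposition}
In any split limit, \(\rho_t \leq d_t\) for every \(t \neq 1\).
\end{proposition}

\emph{Proof:} Set \(j=d_t+1\). By equation (2) with \(\delta=1\), we have \(j \leq d\). Suppose that \(T \in \mathcal{P}_j\) is non-zero and \(t\)-pure. For \(0<c<1\) and \(R\) large, set \(\omega=\omega^{(R)}\) and consider the ample class
\[\chi=\omega_t+c(\omega-\omega_t).\]
By equation (3), as \(R \rightarrow \infty\) the ratios \(\omega^{d-j+1}\chi^{j-1}/\omega^d\) and \(\omega^{d-j}\chi^j/\omega^d\) converge to polynomials in \(c\). The first has a positive constant term, and the second has constant term zero. So we can fix \(c\), and then \(R\), such that
\[\omega^{d-j+1}\chi^{j-1}>2d\,\omega^{d-j}\chi^j.\]
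By purity,
\[T(\omega-2\chi,\chi,\dots,\chi)=-T(\omega_t,\dots,\omega_t)=-T(\omega,\dots,\omega)<0.\]
Choose ample rational classes \(L\) and \(A\) so close to \(\omega\) and \(\chi\) that both strict inequalities persist.

Fix an ample line bundle \(M\) such that \(T_X \otimes M\) is globally generated. Every \((f^n)^*M\) with \(n \in \mathbb{Z}\) has the same properties. Choose \(c'\) such that \(c'\omega-M\) and \(c'\omega-A\) are ample. Lemma 4.2 and purity give
\begin{align*}
0<-T(L-2A,A,\dots,A) &\leq b\,T(\phi^nM,A,\dots,A) \\
&\leq b(c')^j\,T(\phi^n\omega_t,\omega_t,\dots,\omega_t)
\end{align*}
for every \(n \in \mathbb{Z}\). Since \(t \neq 1\), the class \(\phi^n\omega_t\) tends to zero as \(n\) tends to one of \(\pm\infty\). This is a contradiction. \(\Box\)

\subsection{From Cycles to Operators}

We need to convert inequalities between intersection numbers into bounds on operators. The following statement is a special case of the numerical criterion of Datar and Pingali \cite{DaP} for the equation \(\Omega^d=c\,\Xi^j \wedge \Omega^{d-j}+c'\,\Xi^d\), where \(c'>0\) is the constant determined by integration over \(X\). For \(j=d\) it follows from Yau's theorem \cite{Yau}.

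\begin{theorem}[\cite{DaP}]
Let \(\Xi\) be a K\"ahler form with class \(\chi\) on a projective manifold \(X\) of dimension \(d\), let \(\omega\) be a K\"ahler class, and let \(1 \leq j \leq d\) and \(c>0\). Suppose that
\[c\,\chi^j\omega^{q-j} \cdot Y<\omega^q \cdot Y\]
for every subvariety \(Y \subseteq X\) of dimension \(q \geq j\). Then \(\omega\) contains a K\"ahler form \(\Omega\) such that \(c\,\Xi^j \wedge \Omega^{d-j} \leq \Omega^d\) at every point.
\end{theorem}

The conclusion bounds the \(j\)-th elementary symmetric function of the (positive) eigenvalues of \(\Xi\) relative to \(\Omega\), and hence bounds the pointwise norm of \(\Xi^j\). So the operator \(\chi^j\) on \(H\) has norm at most \(C/c\) for \(\langle\,,\rangle_\omega\).

\begin{proposition}
There is a split limit in which \(r_t \leq \rho_t\) for every \(t\).
\end{proposition}

\emph{Proof:} Fix \(R \geq 1\) and a \(2R\)-stable class \(\theta \in V\). The operator \(G_n=(1+\phi)^n\) preserves the ample cone and each \(V_s\), so \(G_n\theta\) is also \(2R\)-stable. Fix \(t\) with \(\rho_t<d\), and set \(j=\rho_t+1\). We claim that, when \(n\) is large, every class \(\omega=(G_n\theta)(x)\) with \(\|x\|_\infty \leq R\) satisfies
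\begin{equation}
|T(\omega_t,\dots,\omega_t)| \leq e^{-R}\,T(\omega,\dots,\omega) \quad \text{for all } T \in \mathcal{P}_j.
\end{equation}

For \(\mathbf{s} \in \Sigma^j\), let \(T_\mathbf{s}\) be the restriction of \(T\) to \(V_{s_1} \times \dots \times V_{s_j}\), and write \(\mathbf{t}=(t,\dots,t)\). Since \(\mathcal{P}_j\) is closed and contains no non-zero \(t\)-pure form, there is a constant \(c_1\) such that
\[\|T_\mathbf{t}\| \leq c_1\max_{\mathbf{s} \neq \mathbf{t}}\|T_\mathbf{s}\| \quad \text{for all } T \in \mathcal{P}_j.\]
Set \(z=t/(1+t)\) and \(l=\lfloor zn \rfloor\). The function \(w(s)=(1+s)s^{-z}\) has a strict minimum on \((0,\infty)\) at \(s=t\). On \(V_s\), the operator \(G_n\phi^{-l}\) and its inverse have norms \(w(s)^ne^{o(n)}\) and \(w(s)^{-n}e^{o(n)}\), respectively.

Let \(T'\) and \(T''\) be the forms obtained from \(T\) by applying \(\phi^l\) and \(G_n\), respectively, to each argument. Then \(T' \in \mathcal{P}_j\), and so
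\begin{align*}
\|T''_\mathbf{t}\| &\leq w(t)^{jn}e^{o(n)}\|T'_\mathbf{t}\| \leq w(t)^{jn}e^{o(n)}\max_{\mathbf{s} \neq \mathbf{t}}\|T'_\mathbf{s}\| \\
&\leq e^{o(n)}\max_{\mathbf{s} \neq \mathbf{t}}\Big(\frac{w(t)^j}{w(s_1) \cdots w(s_j)}\Big)^n\|T''_\mathbf{s}\|.
\end{align*}
Thus \(\|T''_\mathbf{t}\|/\|T''\|\) tends to zero as \(n \rightarrow \infty\), uniformly in \(T \neq 0\). The form \(T''\) is non-negative on ample classes, and the classes \(\theta(x)\) fill a compact subset of the ample cone. So \(\|T''\| \leq c_2T''(\theta(x),\dots,\theta(x))\), where \(c_2\) does not depend on \(n\), \(x\), or \(T\). Since \(\omega=G_n(\theta(x))\), the claim follows.

Choose \(n\) so that inequality (4) holds for all of the relevant \(t\). Applying Lemma 3.3 to \(G_n\theta\) gives an \(R\)-stable class \(\omega=\omega^{(R)}\) that satisfies (4) and has \(\epsilon(\omega) \leq C/R\). These classes form a split sequence.

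The class \(\chi=\omega_t+e^{-R}(\omega-\omega_t)\) is ample, and so are \(2\omega \pm \omega_t\) and \(2\omega \pm (\omega-\omega_t)\). Hence \(|T|\) is at most \(2^jT(\omega,\dots,\omega)\) on any \(j\)-tuple formed from \(\omega_t\) and \(\omega-\omega_t\). Expanding and using (4) gives
\[T(\chi,\dots,\chi) \leq Ce^{-R}\,T(\omega,\dots,\omega) \quad \text{for all } T \in \mathcal{P}_j.\]
This applies to the form defined by \(\omega^{q-j} \cdot Y\), for any subvariety \(Y\) of dimension \(q \geq j\). By Theorem 4.4, the operator \(\chi^j\) has norm at most \(Ce^{-R}\). In a split limit of our sequence, \(\chi\) converges to \(a_t\); so \(a_t^j=0\) and \(r_t \leq \rho_t\). When \(\rho_t=d\), there is nothing to prove. \(\Box\)

\subsection{Proof of Theorem 1.1}

\noindent \emph{Proof of Theorem 1.1:} Part (1) follows from Proposition 2.2 and Theorem 1.2(1), after discarding the factors equal to one.

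For (2), take the split limit given by Proposition 4.5. Since \(d_t \leq r_t\), Proposition 4.3 gives
\begin{equation}
d_t=r_t=\rho_t \quad \text{for every } t \neq 1.
\end{equation}
Let \(t_1 \geq \dots \geq t_d\) be the list in which each \(t \in \Sigma\) appears \(d_t\) times; by equation (2), \(t_1 \cdots t_d=1\). Proposition 3.6 and equation (5) show that every eigenvalue \(\alpha\) on \(H^k\) satisfies
\begin{equation}
|\alpha|^2=t_1^{n_1} \cdots t_d^{n_d} \quad \text{with } n_i \in \{0,1,2\} \text{ and } n_1+\dots+n_d \leq k.
\end{equation}

It remains to show that \(t_p=\mu_p\) for each \(p\). By equation (3), the class \(\omega_{t_1} \cdots \omega_{t_p}\) is non-zero when \(R\) is large. It is a generalized eigenvector in \(H^{p,p}(X)\), so \(\lambda_p \geq t_1 \cdots t_p\). If \(t_p \geq 1\), then equation (6) with \(k=2p\) gives the reverse inequality. If \(t_p<1\), we use Poincar\'e duality: \(\lambda_p^{-1}\) is the magnitude of an eigenvalue on \(H^{2d-2p}\), so equation (6) gives \(\lambda_p^{-1} \geq t_{p+1} \cdots t_d\). In both cases, \(\lambda_p=t_1 \cdots t_p\). \(\Box\)

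\begin{remark}
The proof shows that, for an automorphism of a projective manifold, the blocks in Theorem 1.2 can be chosen so that \(j_t\) is at most the number of multipliers equal to \(t\), for every \(t \neq 1\). It also shows that every product of \(p\) multipliers with distinct indices is an eigenvalue on \(H^{p,p}(X)\).
\end{remark}

\section{Examples of Cohomological Spectra}

\subsection{Tori and Their Blow-Ups}

On a torus, an eigenvalue on \(H^k\) has the form \(\prod_{i \in I}\gamma_i\prod_{i \in J}\overline{\gamma_i}\) with \(|I|+|J|=k\). Its squared magnitude is \(\prod\mu_i^{n_i}\), where \(n_i\) counts the sets among \(I\) and \(J\) that contain \(i\). So no value with \(n_i \in \{0,1,2\}\) and \(\sum n_i=k\) can be removed from Theorem 1.1.

The inequality \(\sum n_i \leq k\) cannot be replaced by an equality. Let \(g\) be an automorphism of an abelian surface \(A\) that fixes the origin and has entropy \(\log(\lambda)>0\), and let \(X\) be the blow-up of \(A \times A\) along \(A \times \{0\}\). The automorphism induced by \(g^2 \times g\) has multipliers \(\lambda^2\), \(\lambda\), \(\lambda^{-1}\), and \(\lambda^{-2}\), and the exceptional divisor contributes a copy of \(H^{k-2}(A)\) to \(H^k(X)\). More simply, blow up the origin of \(E^3\), where \(E\) is an elliptic curve, and act by a matrix in \(\mathrm{GL}_3(\mathbb{Z})\) with no eigenvalue of magnitude one. Then \(1\) is an eigenvalue on \(H^2\), but no product of two multipliers is equal to \(1\).

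\subsection{Surfaces and Threefolds}

Let \(f\) be an automorphism of a compact K\"ahler manifold, and take \(\Sigma=\{1,\mu_1,\dots,\mu_d\}\). A block has lowest degree \(d-\sum j_t\), and all of its degrees have the same parity. Exactly one block meets \(H^0\), and its eigenvalues on \(H^2\) belong to \(\Sigma\). Any other block that meets \(H^2\) has \(\sum j_t=d-2\).

When \(d=2\), these other blocks consist of single eigenvalues of magnitude one. Thus we recover the fact that a positive entropy is the logarithm of a Salem number.

When \(d=3\), every eigenvalue on \(H^2\) has magnitude \(1\), \(\mu_i\), or \(\mu_i^{-1/2}\) for some \(i\). Lo Bianco \cite{LoB} had shown that \(|\alpha|^{(-2)^N}\) belongs to \(\Sigma\) for some integer \(N \geq 0\); we find that \(N \leq 1\) always suffices.

\section{Limitations on Dynamical Degrees}

\subsection{Galois Conjugates}

The dynamical degree \(\lambda_p\) is an eigenvalue of \(f^*\) on \(H^{2p}(X,\mathbb{Q})\), and hence so is each of its Galois conjugates. Theorem 1.1 therefore has the following consequence.

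\begin{proposition}
Let \(f\) be an automorphism of a compact K\"ahler manifold \(X\) of dimension \(d\).
\begin{itemize}
\item[1)] The magnitudes of the eigenvalues of \(f^*\) on \(H^*(X,\mathbb{C})\) generate a multiplicative group of rank at most \(d-1\).
\item[2)] The conjugates of \(\lambda_1\) lie on at most \((d+1)(d+2)/2\) circles centered at the origin. If \(X\) is projective, then the conjugates of all of the dynamical degrees lie on at most \(3^d\) such circles.
\item[3)] If \(\lambda_1\) is totally real or is a Pisot number, then its degree over \(\mathbb{Q}\) is at most \((d+1)(d+2)\).
\end{itemize}
\end{proposition}

\emph{Proof:} The group in (1) is contained in the group generated by the numbers \(\sqrt{\mu_i}\), whose product is \(1\). Part (2) follows by counting the possible exponents in Theorem 1.1. In (3), each circle carries at most two conjugates; for Pisot numbers, this is a result of Smyth \cite{Smy}. \(\Box\)

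\medskip
In particular, for fixed \(d\), only finitely many Pisot numbers below any given bound are first dynamical degrees of automorphisms of \(d\)-dimensional compact K\"ahler manifolds.

\subsection{Proof of Theorem 1.3}

\noindent \emph{Proof of Theorem 1.3:} By equivariant embedded resolution and the birational invariance of dynamical degrees \cite{D_S}, we may assume that \(Y\) is smooth. Suppose that \(t \neq 1\) occurs \(j \geq 1\) times among the multipliers of \(f|_Y\). Applying equation (5) to \(f|_Y\) gives a non-zero \(t\)-pure form in the cone \(\mathcal{P}_j\) of \(Y\).

Restriction from the ambient manifold \(X\) to \(Y\) preserves ample classes, and it maps each generalized eigenspace into the generalized eigenspace with the same eigenvalue. So we obtain a form \(T \in \mathcal{P}_j\) on \(X\) that is positive on ample classes and vanishes on \(V_{s_1} \times \dots \times V_{s_j}\) unless every \(s_i\) equals \(t\). Since \(V\) contains an ample class, it follows that \(t \in \Sigma\) and \(\rho_t \geq j\). By \S 4.3, \(\rho_t\) is the number of multipliers of \(f\) that are equal to \(t\). \(\Box\)

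\end{document}
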